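\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\title{Linear hyperbolic groups need not be conjugacy separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a torsion free hyperbolic subgroup of $SL_n(\Z)$ none of whose finite index subgroups is conjugacy separable. The proof compares a complex hyperbolic surface with one of its Galois conjugates. The same comparison shows that hyperbolicity of a finitely presented linear group is not determined by its finite quotients, and that the profinite completion of a torsion free linear hyperbolic group can have torsion.
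\end{abstract}

\section{Introduction}

A finitely generated group is hyperbolic if the geodesic triangles in its Cayley graph are uniformly thin. This class, introduced by Gromov \cite{Gr}, contains the free groups of finite rank and the uniform lattices in $SL_2(\C)$ and in the other simple Lie groups of real rank one. A central problem about these groups is how well they are approximated by their finite quotients. For their basic theory see \cite{BH}.

A group is conjugacy separable if any two elements that become conjugate in all its finite quotients are already conjugate. This property implies residual finiteness, and it goes back to Mal'cev's approach to the conjugacy problem \cite{Mal}.

Chagas and Zalesskii \cite{CZ} proved that the Bianchi groups, and all non-uniform arithmetic lattices in $SL_2(\C)$, are conjugacy separable. They start from a conjugacy separable subgroup of finite index, supplied by work of Minasyan \cite{Mi}, and pass to the whole lattice by controlling centralizers in the profinite completion. Conjugacy separability has since been proved for fundamental groups of compact orientable $3$-manifolds \cite{HWZ} and for free-by-cyclic groups \cite{DHKT}. Minasyan and Zalesskii \cite{MZ} proved it for virtually compact special hyperbolic groups, which by Agol's theorem \cite{A} include all cocompactly cubulated hyperbolic groups.

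In the other direction, a hyperbolic group that is not residually finite was constructed in 2026 \cite{O}. That group is not linear, and it fails to be conjugacy separable because its finite quotients do not even tell its elements apart. There remains the question whether a residually finite hyperbolic group, or at least a linear one, must be conjugacy separable. Without hyperbolicity the answer is no: Stebe \cite{St} showed this for $SL_n(\Z)$, $n\geq 3$, using the congruence subgroup property. As far as we know, no residually finite hyperbolic counterexample was known. Our main result supplies one.

\begin{thm}\label{main}
For some $n$ there is a torsion free hyperbolic subgroup $H$ of $SL_n(\Z)$ such that no finite index subgroup of $H$ is conjugacy separable.
\end{thm}

So residual finiteness does not imply conjugacy separability for hyperbolic groups, not even after passing to a subgroup of finite index.

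Wilton and Zalesskii \cite{WZ} proved that the profinite completion of a virtually special hyperbolic group does not contain $\widehat\Z\times\widehat\Z$, and used this to recognize hyperbolic $3$-manifolds from their finite quotients. The Rips construction gives non-hyperbolic groups with the same finite quotients as a residually finite hyperbolic group (cf.\ \cite{BG}), but these are not finitely presented and do not contain $\Z\times\Z$. Our group shows that finite quotients cannot detect hyperbolicity even among linear groups with finite classifying spaces.

\begin{thm}\label{invariant}
The hyperbolic group $H$ has the same profinite completion as a subgroup $H'$ of some $SL_n(\Z)$ that has a finite classifying space and contains $\Z\times\Z$. Moreover, $\widehat H$ contains $\widehat\Z\times\widehat\Z$.
\end{thm}

A small change in the construction gives a hyperbolic version of the examples of Lubotzky \cite{Lu}.

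\begin{thm}\label{torsion}
For some $n$ there is a torsion free hyperbolic subgroup of $SL_n(\Z)$ whose profinite completion contains an element of order $2$.
\end{thm}

The idea is as follows. The complex hyperbolic plane contains triangles of complex lines with angles $\pi/2,\pi/5,\pi/5$, but none with angles $\pi/2,2\pi/5,2\pi/5$. A triangle of the first kind in a compact complex hyperbolic surface lifts to every finite cover. An automorphism of $\C$ carries the surface to another one and changes the angles into those of the second kind. So the new surface has such a triangle in every finite cover, but not in its universal cover. We enlarge its fundamental group by involutions, one for each line, two of which commute when their lines meet at angle $2\pi/5$. The missing third side of the triangle then becomes an element of the profinite completion that centralizes an element of infinite order, and this destroys conjugacy separability.

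That conjugate varieties have the same finite covers, although their fundamental groups may differ, is due to Serre \cite{Se}. Milne and Suh \cite{MS} and Stover \cite{Sto} exploited this for Shimura varieties and ball quotients. The enlarged groups are graph-wreath products in the sense of Kropholler and Martino \cite{KM}. The link between profinite centralizers and conjugacy in subgroups of finite index comes from \cite{Mi} and \cite{CZ}. The results of \cite{O} are not used.

\section{General Results}

We write $\widehat G$ for the profinite completion of a group $G$, and $\overline S$ for the closure in $\widehat G$ of the image of a subset $S\subseteq G$. Two elements are conjugate in every finite quotient of $G$ exactly when their images are conjugate in $\widehat G$. If $L$ has finite index in $G$, then $\overline L=\widehat L$ and $\widehat G=\overline L\,G$. A homomorphism from $G$ to a finite group and its extension to $\widehat G$ are denoted by the same letter. A \emph{cofinal chain} in $G$ is a descending sequence of normal subgroups of finite index such that every finite index subgroup contains one of them.

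Our criterion is a variant of one direction of Proposition 3.2 in \cite{Mi}.

\begin{pro}\label{criterion}
Let $K$ be a normal subgroup of finite index in a group $G$ and let $x\in G$. Suppose that
\begin{itemize}
\item $C_G(x^m)\leq K$ for every $m\geq 1$;
\item some $z\in\widehat G\setminus\overline K$ commutes with $x$.
\end{itemize}
Then no finite index subgroup of $K$ is conjugacy separable.
\end{pro}

\begin{proof}
Let $L\leq K$ have finite index and let $N$ be its normal core in $G$. Choose $m\geq1$ with $y=x^m\in N$. Since $\widehat G=\overline N G$, there are $g\in G$ and $\nu\in\overline N$ with $g=\nu z$ in $\widehat G$. As $\nu\in\overline K$ and $z\notin\overline K$, we have $g\notin K$.

The element $y'=gyg^{-1}$ lies in $N$ and equals $\nu y\nu^{-1}$ in $\widehat G$. So $y$ and $y'$ are conjugate in $\widehat L$. If $y'=hyh^{-1}$ with $h\in L$, then $h^{-1}g\in C_G(x^m)\leq K$, and so $g\in K$, a contradiction.
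\end{proof}

\begin{deff}
Let $\Gamma$ be a finitely generated group. A \emph{$\Gamma$-graph} is a simplicial graph $\Delta$, not necessarily locally finite, on which $\Gamma$ acts with finitely many orbits of vertices and of edges, in such a way that no edge joins two vertices of the same orbit. We number the vertex orbits $A_1,\dots,A_r$ and write $\Gamma_v$ for the stabilizer of a vertex $v$.
\end{deff}

Let $W(\Delta)$ be the right-angled Coxeter group of $\Delta$. It is generated by involutions $s_v$, one for each vertex, subject to the relations $s_vs_w=s_ws_v$ for adjacent $v$ and $w$. Put
$$G(\Delta)=W(\Delta)\rtimes\Gamma,\qquad \gamma s_v\gamma^{-1}=s_{\gamma v}.$$
This is a finitely generated group. Let
$$\eps=(\eps_1,\dots,\eps_r):G(\Delta)\longrightarrow(\Z/2)^r$$
be the homomorphism that kills $\Gamma$ and sends $s_v$ to the $i$-th basis vector for $v\in A_i$.

We use the following standard facts (see \cite{D}). The generators corresponding to a set of vertices generate the Coxeter group of the induced subgraph. All reduced words for an element of $W(\Delta)$ involve the same set of vertices, called its support. An element of finite order is conjugate to a product of generators whose vertices are pairwise adjacent. In particular, if $\Gamma$ is torsion free then so is $\ker\eps$.

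If $\Delta$ has no triangles, the Davis complex $\Sigma$ of $W(\Delta)$ is a CAT(0) square complex. Its vertices are the elements of $W(\Delta)$, its edges are the cosets of the subgroups $\langle s_v\rangle$, and its squares are the cosets of the subgroups $\langle s_v,s_w\rangle$ with $v,w$ adjacent. Every vertex link is a copy of $\Delta$. The group $G(\Delta)$ acts on $\Sigma$ with finitely many orbits of cells, and the stabilizers of the cells at the vertex $1$ are
\begin{equation}\label{stab}
\Gamma,\qquad \langle s_v\rangle\times\Gamma_v,\qquad \langle s_v,s_w\rangle\times(\Gamma_v\cap\Gamma_w).
\end{equation}

For a normal subgroup $N$ of finite index in $\Gamma$, let $N\backslash\Delta$ be the simplicial graph whose vertices are the $N$-orbits of vertices, two orbits being adjacent if they contain adjacent vertices. It is a finite $\Gamma/N$-graph.

\begin{pro}\label{completion}
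Let $\Delta$ be a $\Gamma$-graph and $\Delta'$ a $\Gamma'$-graph, and let $(N_j)$ and $(N_j')$ be cofinal chains in $\Gamma$ and $\Gamma'$. Suppose that we are given isomorphisms
$$\Gamma'/N_j'\longrightarrow\Gamma/N_j,\qquad f_j:N_j'\backslash\Delta'\longrightarrow N_j\backslash\Delta$$
that commute with the projections from level $j+1$ to level $j$, such that each $f_j$ is equivariant and preserves the numbering of the orbits. Then there is an isomorphism $\Theta:\widehat{G(\Delta')}\to\widehat{G(\Delta)}$ with $\eps\Theta=\eps$. If $f_j(N_j'v')=N_jv$ for all $j$, then $\Theta(s_{v'})=s_v$.
\end{pro}

\begin{proof}
The groups $G_j=W(N_j\backslash\Delta)\rtimes\Gamma/N_j$ form an inverse system of quotients of $G(\Delta)$. A homomorphism from $G(\Delta)$ to a finite group kills some $N_j$. It then takes the same value on $s_v$ and on $s_{\gamma v}=\gamma s_v\gamma^{-1}$ for all $\gamma\in N_j$, so it factors through $G_j$. Hence $\widehat{G(\Delta)}=\varprojlim\widehat{G_j}$. The same holds for $\Delta'$. The given maps induce compatible isomorphisms $G_j'\to G_j$, and we take $\Theta$ to be the limit of their completions.
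\end{proof}

\begin{lem}\label{axis}
Suppose that the $\Gamma$-graph $\Delta$ has no triangles. Let $a,b$ be distinct non-adjacent vertices with no common neighbour, and put $x=s_as_b$. If $g\in G(\Delta)$ conjugates a non-trivial power of $x$ to a power of $x$, then $g\in\langle s_a,s_b\rangle\Gamma$.
\end{lem}

\begin{proof}
Let $\ell$ be the line in $\Sigma$ with vertex set $\langle s_a,s_b\rangle$, whose edges are labelled alternately by $a$ and $b$. At each vertex its two directions are at distance at least $3\pi/2$ in the link. So $\ell$ is a geodesic, and it is an axis of every non-trivial power of $x$.

Any other axis of such a power would bound a flat strip together with $\ell$ \cite[II.6.8, II.2.13]{BH}. The strip would give a path of length $\pi$ between the directions $a$ and $b$ in the link of $1$, which is impossible. So the axis is unique and $g\ell=\ell$. In particular the vertex $g\cdot1$ lies in $\langle s_a,s_b\rangle$. Since the stabilizer of $1$ is $\Gamma$, the lemma follows.
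\end{proof}

For hyperbolicity we use Martin's combination theorem. It was proved for simple complexes of groups in \cite{Ma1} and for general ones in \cite{Ma2}.

\begin{thm}[Martin]\label{martin}
Let a group $G$ act simplicially and isometrically, without inversions and with finite quotient, on a piecewise Euclidean CAT(0) simplicial complex $X$. Suppose that
\begin{itemize}
\item $X$ is Gromov hyperbolic;
\item the stabilizer of each simplex is hyperbolic, and is quasiconvex in the stabilizer of each of its faces;
\item the subsets of $X$ with infinite pointwise stabilizer have uniformly bounded diameter.
\end{itemize}
Then $G$ is hyperbolic.
\end{thm}

\begin{pro}\label{hyperbolic}
Let $\Gamma$ be hyperbolic and let $\Delta$ be a $\Gamma$-graph with no cycles of length $3$ or $4$. Suppose that each $\Gamma_v$ is quasiconvex in $\Gamma$ and that $\Gamma_v\cap\Gamma_w$ is finite for $v\neq w$. Then $G(\Delta)$ is hyperbolic.
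\end{pro}

\begin{proof}
We apply Theorem \ref{martin} to the second barycentric subdivision of $\Sigma$. Replace each square of $\Sigma$ by a regular square of the real hyperbolic plane with angles $2\pi/5$. Every cycle in a vertex link then has length at least $2\pi$, so the new metric is CAT($-1$) \cite[II.5]{BH}. It is quasi-isometric to the old one, so $\Sigma$ is Gromov hyperbolic.

By (\ref{stab}), the stabilizer of a simplex is finite or conjugate to one of $\Gamma$, $\Gamma_v$, $\langle s_v\rangle\times\Gamma_v$. Each inclusion into the stabilizer of a face is the inclusion of a finite subgroup, of a subgroup of finite index, or is conjugate to some $\Gamma_v\leq\Gamma$. This gives the second condition.

Suppose that an infinite subgroup fixes two points of $\Sigma$. A subgroup $P$ of finite index in it fixes the vertices of the smallest cells containing these points. After translating, we may take a vertex of the first cell to be $1$, so that $P\leq\Gamma$. Let $u\in W(\Delta)$ be a vertex of the second cell. Then $P$ permutes the finite support of $u$, and an infinite subgroup of $P$ fixes this support pointwise. By hypothesis the support has at most one element, so $u$ is $1$ or a generator. Hence the two points are at distance at most $1+2\sqrt2$.
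\end{proof}

\begin{pro}\label{linear}
Let $\Delta$ be a $\Gamma$-graph, where $\Gamma$ is linear over $\Z$, and let $\mathcal O\subset\R$ be the ring of integers of a number field. Suppose that
\begin{itemize}
\item there is a symmetric $\Gamma$-invariant matrix $\beta(v,w)$ of finite rank, indexed by the vertices and with entries in $\mathcal O$, such that $\beta(v,v)=2$, $\beta(v,w)=0$ for adjacent $v,w$, and $\beta(v,w)\leq-2$ for all other pairs;
\item for every finite set $S$ of vertices, some vertex outside $S$ has no neighbour in $S$.
\end{itemize}
Then $G(\Delta)$ embeds in some $SL_n(\Z)$.
\end{pro}

\begin{proof}
Let $V$ be the real vector space with a basis $(e_v)$ indexed by the vertices, and regard $\beta$ as a bilinear form on $V$. The formulas
$$s_v(\xi)=\xi-\beta(\xi,e_v)e_v,\qquad \gamma(e_v)=e_{\gamma v}$$
define an action of $G(\Delta)$ that preserves $\beta$. By the theorem of Tits and Vinberg, $W(\Delta)$ acts faithfully on $V$ (see \cite{V} or \cite[Section 4.2]{BB}; it suffices to check this on finite subgraphs).

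Let $V^\perp$ be the radical of $\beta$, and let $U$ be the kernel of the action of $W(\Delta)$ on the finite-dimensional space $V/V^\perp$. Since $W(\Delta)$ fixes $V^\perp$ pointwise, $U$ embeds in the abelian group $\operatorname{Hom}(V/V^\perp,V^\perp)$. Suppose that $1\neq u\in U$. Let $S$ be the support of $u$, and let $v\notin S$ have no neighbour in $S$. The elements $u$ and $s_vus_v$ of $U$ do not commute, because they lie in the free product $\langle s_w:w\in S\rangle*\langle s_v\rangle$. This is a contradiction, so $U=1$.

Let $M$ be the $\mathcal O$-span of the images of the $e_v$ in $V/V^\perp$. It is invariant under $G(\Delta)$. Choose vertices $v_1,\dots,v_d$ whose vectors give a basis of $V/V^\perp$. The map $\xi\mapsto(\beta(\xi,e_{v_i}))_i$ embeds $M$ in $\mathcal O^d$, so $M$ is a free abelian group of finite rank. The homomorphism $G(\Delta)\to\operatorname{Aut}(M)\times\Gamma$ has kernel $U=1$. Thus $G(\Delta)$ embeds in some $GL_n(\Z)$, and hence in $SL_{n+1}(\Z)$.
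\end{proof}

\section{Groups built from complex hyperbolic lattices}

Let $\langle\ ,\ \rangle$ be a Hermitian form of signature $(2,1)$ on $\C^3$. The complex hyperbolic plane $\B$ is the set of negative lines, and its group of holomorphic automorphisms is $PU(2,1)$; see \cite{Go}. By a \emph{reflection} we mean the image in $PU(2,1)$ of a map $\xi\mapsto\xi-2\langle\xi,e\rangle e$ with $\langle e,e\rangle=1$. We call $e$ its \emph{polar vector}. Its fixed set in $\B$, which consists of the negative lines orthogonal to $e$, is its \emph{mirror}. Every other involution in $PU(2,1)$ fixes exactly one point of $\B$.

For reflections $v,w$ with polar vectors $e,f$ put
$$t(v,w)=4\,|\langle e,f\rangle|^2 .$$
If $v\neq w$, the two linear maps preserve the plane spanned by $e$ and $f$. Computing in the basis $e,f$, one finds that their product acts on this plane with determinant $1$ and trace $t(v,w)-2$.

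\begin{lem}\label{angles}
Let $v,w$ be distinct reflections.
\begin{enumerate}
\item[(i)] Their mirrors meet if and only if $t(v,w)<4$. If they meet at $z$, then $t(v,w)=2+\tr d_z(vw)$, the trace being taken on the holomorphic tangent space.
\item[(ii)] They commute if and only if $t(v,w)=0$.
\item[(iii)] If they commute, then $t(v,u)+t(w,u)\geq4$ for every reflection $u$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The mirrors meet exactly when $e$ and $f$ span a positive definite plane, that is, when $|\langle e,f\rangle|<1$. This plane is then $z^\perp$. Both linear maps fix $z$ pointwise, so they act on $T_z\B=\operatorname{Hom}(z,z^\perp)$ as they do on $z^\perp$.

(ii) The reflection $vwv$ has polar vector $f-2\langle f,e\rangle e$. This is proportional to $f$ exactly when $\langle f,e\rangle=0$.

(iii) Here $e,f$ are orthonormal and their orthogonal complement is negative. So the polar vector $g$ of $u$ satisfies $1=\langle g,g\rangle\leq|\langle g,e\rangle|^2+|\langle g,f\rangle|^2$.
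\end{proof}

\begin{lem}\label{finite}
Let $\Lambda$ be a uniform lattice in $PU(2,1)$.
\begin{enumerate}
\item[(i)] For each $T$, the pairs of reflections $(v,w)$ in $\Lambda$ with $t(v,w)\leq T$ form finitely many $\Lambda$-conjugacy classes. In particular, $t$ takes only finitely many values in each bounded interval.
\item[(ii)] If $v,w\in\Lambda$ are reflections with $t(v,w)=4$, then $v=w$.
\item[(iii)] There is a finite set $\Omega\subset\Lambda\setminus\{1\}$ with the following property. If $v_1,v_2,w_1,w_2\in\Lambda$ are reflections with $w_1\neq w_2$ and $t(v_i,w_j)<4$ for all $i,j$, then each of $v_1v_2$ and $(v_1v_2)^2$ is trivial or conjugate in $\Lambda$ to an element of $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $t(v,w)\geq 4$, the distance between the mirrors is a fixed multiple of $\operatorname{arccosh}|\langle e,f\rangle|$, and otherwise it is $0$. So a bound on $t(v,w)$ gives a point that $v$ and $w$ both move a bounded distance. After conjugating in $\Lambda$, this point lies in a fixed compact set. Only finitely many elements of $\Lambda$ move a point of that set a bounded distance.

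(ii) If $v\neq w$, the product of the linear maps acts on the span of $e,f$ with trace $2$ and determinant $1$. It is not the identity there, since the two maps have different $(-1)$-eigenlines. So $vw$ is not semisimple, which cannot happen in a uniform lattice.

(iii) The polar vectors of $v_1,v_2,w_1,w_2$ are linearly dependent, so their Gram matrix
$$\begin{pmatrix}P&C\\ C^*&Q\end{pmatrix}$$
is singular. The $2\times2$ blocks $P$ and $Q$ have eigenvalues $1\pm p$ and $1\pm q$, where $t(v_1,v_2)=4p^2$, $t(w_1,w_2)=4q^2$ and $p,q\geq0$. The entries of $C$ have modulus less than $1$, so $\|C\|\leq2$. If $p>1$, then $Q-C^*P^{-1}C$ is singular, and therefore
$$|1-q|\leq\|C^*P^{-1}C\|\leq\frac4{p-1}.$$
By (i) and (ii), $|1-q|$ is bounded below by a positive constant that depends only on $\Lambda$. Hence $p$ is bounded, and (i) gives finitely many conjugacy classes of pairs $(v_1,v_2)$.
\end{proof}

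Let $N$ be a torsion free normal subgroup of finite index in a uniform lattice $\Lambda$. The finite group $\Phi=\Lambda/N$ acts faithfully on the compact complex surface $Y=N\backslash\B$. A \emph{fixed curve} of $(Y,\Phi)$ is a pair $(g,Z)$, where $g\in\Phi$ is an involution and $Z$ is a one-dimensional component of its fixed set in $Y$.

\begin{lem}\label{curves}
Send a reflection $v\in\Lambda$ to the pair consisting of $vN$ and the image of its mirror. This gives a $\Phi$-equivariant bijection from the $N$-conjugacy classes of reflections in $\Lambda$ to the fixed curves. The group $C_N(v)$ acts cocompactly on the mirror of $v$.

Let $0\leq\tau<4$. Two distinct classes, with fixed curves $(g,Z)$ and $(g',Z')$, contain reflections $v,w$ with $t(v,w)=\tau$ if and only if there is a point $y\in Z\cap Z'$ with $2+\tr d_y(gg')=\tau$.
\end{lem}

\begin{proof}
Let $g\in\Phi$ be an involution, and let $z\in\B$ lie over a fixed point of $g$. Since $N$ acts freely, exactly one element of the coset $g$ fixes $z$, and this element is an involution. So the preimage in $\B$ of the fixed set of $g$ is the disjoint union of the fixed sets of the involutions in the coset $g$. These form a locally finite family of mirrors and points.

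The one-dimensional components in $Y$ therefore correspond to the $N$-classes of reflections in the coset. The component of $v$ is the quotient of its mirror by $C_N(v)$, and it is closed in $Y$, hence compact. The last assertion follows from Lemma \ref{angles}(i), applied at a point of $\B$ over $y$.
\end{proof}

\begin{deff}
Let $\Lambda$ be a uniform lattice in $PU(2,1)$ and $\Gamma$ a torsion free normal subgroup of finite index. Choose distinct $\Gamma$-conjugacy classes $A_1,\dots,A_r$ of reflections in $\Lambda$. For some of the pairs $i\neq j$ choose algebraic integers $\tau_{ij}=\tau_{ji}\in[0,4)$. The associated \emph{mirror graph} has vertex set $A_1\cup\dots\cup A_r$. Two vertices $v\in A_i$ and $w\in A_j$ are adjacent if $\tau_{ij}$ has been chosen and $t(v,w)=\tau_{ij}$.
\end{deff}

By Lemma \ref{finite}(i), a mirror graph is a $\Gamma$-graph under conjugation.

\begin{pro}\label{mirror}
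Let $\Delta$ be a mirror graph of a uniform arithmetic lattice $\Lambda$.
\begin{enumerate}
\item[(i)] $G(\Delta)$ embeds in some $SL_n(\Z)$.
\item[(ii)] If $\Delta$ has no triangles, then $\ker\eps$ has a finite classifying space.
\item[(iii)] If $\Delta$ has no cycles of length $3$ or $4$, then $G(\Delta)$ is hyperbolic.
\end{enumerate}
\end{pro}

\begin{proof}
(i) We check the hypotheses of Proposition \ref{linear}. Being arithmetic, $\Gamma$ is linear over $\Z$. The preimage $\widetilde\Lambda$ of $\Lambda$ in $SU(2,1)$ is arithmetic too, so its traces are algebraic integers. They lie in a number field because $\widetilde\Lambda$ is finitely generated.

For a reflection $v\in\Lambda$ with polar vector $e$, let $P_v$ be the projection $\xi\mapsto\langle\xi,e\rangle e$. Then $2P_v-1\in\widetilde\Lambda$, and
$$t(v,w)=4\tr(P_vP_w)=1+\tr\big((2P_v-1)(2P_w-1)\big).$$
So the matrix $t(v,w)$ has finite rank. Its entries, together with the $\tau_{ij}$, lie in the ring of integers $\mathcal O$ of a number field contained in $\R$. For a positive integer $R$, and for $v\in A_i$ and $w\in A_j$, put
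$$\beta(v,w)=\begin{cases}
2-R\,(t(v,w)-4)^2&\text{if }i=j,\\
-R\,(t(v,w)-\tau_{ij})^2&\text{if }\tau_{ij}\text{ has been chosen},\\
-2&\text{otherwise.}
\end{cases}$$
This matrix is symmetric and $\Gamma$-invariant, and its entries lie in $\mathcal O$. It has finite rank, since it has finitely many blocks and an entrywise product of matrices of finite rank has finite rank. By Lemma \ref{finite}(i) and (ii), it has the required values once $R$ is large.

Let $S$ be a non-empty finite set of vertices. The pairs of fixed points of loxodromic elements of $\Gamma$ are dense in $\partial\B\times\partial\B$. So there is a loxodromic $\gamma\in\Gamma$ whose two fixed points lie on the boundary of no mirror of an element of $S$. Expanding the polar vectors in eigenvectors of $\gamma$ shows that $t(\gamma^kv\gamma^{-k},w)\to\infty$ as $k\to\infty$, for all $v,w\in S$. For large $k$, the vertex $\gamma^kv\gamma^{-k}$ is therefore outside $S$ and has no neighbour in $S$.

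(ii) and (iii) The group $\Gamma$ is hyperbolic. By Lemma \ref{curves}, $\Gamma_v$ acts freely and cocompactly on a convex disc in $\B$, so it is a quasiconvex closed surface group. A non-trivial element of $\Gamma$ is loxodromic, so it has only one positive eigenline and commutes with at most one reflection. Hence $\Gamma_v\cap\Gamma_w=1$ for $v\neq w$, and (iii) follows from Proposition \ref{hyperbolic}.

By (\ref{stab}), $\ker\eps$ acts on the contractible complex $\Sigma$ without inversions and with finitely many orbits of cells. The stabilizers are trivial or conjugate to $\Gamma$ or to some $\Gamma_v$. All these groups have finite classifying spaces, hence so does $\ker\eps$ \cite[Section 7.3]{Ge}.
\end{proof}

We now turn to Galois conjugation. For a complex projective variety $Y$ and a field automorphism $\sigma$ of $\C$, let $Y^\sigma$ be the variety obtained by applying $\sigma$ to the coefficients of the equations of $Y$. This operation is a functor. The map $y\mapsto y^\sigma$ on complex points is a homeomorphism for the Zariski topology, and it induces $\sigma$-semilinear isomorphisms of tangent spaces.

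We need two known theorems. By Yau \cite{Y}, a compact complex surface with ample canonical bundle and $c_1^2=3c_2$ is a quotient of $\B$ by a torsion free uniform lattice. By Kazhdan \cite{K}, a conjugate of the quotient of a bounded symmetric domain by a torsion free arithmetic lattice is again such a quotient by an arithmetic lattice.

\begin{pro}\label{galois}
Let $\Lambda'$ be a uniform arithmetic lattice in $PU(2,1)$, let $(N_j')$ be a cofinal chain of torsion free subgroups of $\Lambda'$, and let $\sigma\in\operatorname{Aut}(\C)$. Let $a',b'\in\Lambda'$ be distinct commuting reflections. Then there are
\begin{itemize}
\item a uniform arithmetic lattice $\Lambda$ in $PU(2,1)$, with a cofinal chain $(N_j)$ of torsion free subgroups;
\item compatible isomorphisms $\Lambda'/N_j'\to\Lambda/N_j$;
\item compatible equivariant bijections $f_j$ from the $N_j'$-classes of reflections in $\Lambda'$ to the $N_j$-classes of reflections in $\Lambda$,
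\end{itemize}
with the following properties.
\begin{enumerate}
\item[(i)] Suppose that $\tau$ and $\sigma(\tau)$ both lie in $[0,4)$. Two distinct classes contain a pair of reflections with $t=\tau$ if and only if their images under $f_j$ contain a pair with $t=\sigma(\tau)$.
\item[(ii)] There are distinct commuting reflections $a,b\in\Lambda$ such that, for all $j$, the map $f_j$ sends the class of $a'$ to that of $a$ and the class of $b'$ to that of $b$.
\end{enumerate}
\end{pro}

\begin{proof}
Put $Y_j=N_j'\backslash\B$ and $\Phi_j=\Lambda'/N_j'$. The $Y_j$ are projective surfaces with ample canonical bundle and $c_1^2=3c_2$. The coverings $Y_{j+1}\to Y_j$ and the actions of the groups $\Phi_j$ are algebraic. Conjugating by $\sigma$ gives a tower of connected finite unramified coverings $Y_{j+1}^\sigma\to Y_j^\sigma$, with compatible faithful actions of the same groups $\Phi_j$. Ampleness and Chern numbers are preserved by $\sigma$, so the universal cover of $Y_1^\sigma$ is $\B$ by Yau's theorem.

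Let $y_j\in Y_j$ be the image of the point where the mirrors of $a'$ and $b'$ meet. Choose $z\in\B$ over $y_1^\sigma$. The universal covering $\B\to Y_1^\sigma$ lifts uniquely to coverings $\B\to Y_j^\sigma$ that send $z$ to $y_j^\sigma$. Let $N_j$ be their groups of deck transformations, and let $\Lambda\leq PU(2,1)$ be the group of all lifts to $\B$ of the elements of $\Phi_1$. It contains $N_1$ with finite index. So it is a uniform lattice, and it is arithmetic by Kazhdan's theorem.

The lifts of the elements of $\Phi_j$ form a subgroup of $\Lambda$ in which $N_j$ is normal with quotient $\Phi_j$. Since
$$[\Lambda:N_j]=|\Phi_1|\,\deg(Y_j\to Y_1)=|\Phi_j|,$$
this subgroup is all of $\Lambda$. We obtain compatible isomorphisms $\Lambda'/N_j'=\Phi_j\cong\Lambda/N_j$.

Every connected finite covering of $Y_1^\sigma$ is algebraic, by the Riemann existence theorem. Its conjugate by $\sigma^{-1}$ is a covering of $Y_1$, and so is covered by some $Y_j$. Hence the original covering is covered by $Y_j^\sigma$, and the chain $(N_j)$ is cofinal.

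The fixed set of an element of $\Phi_j$ is a smooth subvariety, so its connected components are its irreducible components. Therefore $(g,Z)\mapsto(g,Z^\sigma)$ is an equivariant bijection between the fixed curves of $Y_j$ and those of $Y_j^\sigma$, and it is compatible with the coverings. By Lemma \ref{curves} it defines $f_j$. If $h\in\Phi_j$ fixes $y\in Y_j$, then
$$\tr d_{y^\sigma}h=\sigma(\tr d_yh).$$
Together with the last assertion of Lemma \ref{curves}, this proves (i).

The image of $a'$ in $\Phi_j$ fixes $y_j^\sigma$, so it has a unique lift $a\in\Lambda$ that fixes $z$. This lift does not depend on $j$, because it is also the lift for $j=1$. The component of the fixed set through $y_j^\sigma$ is the conjugate of the fixed curve of $a'$. So $a$ is a reflection, and $f_j$ sends the class of $a'$ to the class of $a$. Define $b$ in the same way. The images of $a'$ and $b'$ in $\Phi_1$ are distinct, since $a'b'$ has order $2$, and so $a\neq b$. The commutator of $a$ and $b$ lies in $N_1$ and fixes $z$, so it is trivial.
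\end{proof}

We apply this to one particular lattice. Let $\phi=(1+\sqrt5)/2$, let $E=\mathbb Q(\sqrt5,\sqrt{-1})$, and let $h$ be the Hermitian form on $E^3$ whose matrix in the standard basis $e_1,e_2,e_3$ is
$$\begin{pmatrix}2&0&-\phi\\0&2&-\phi\\-\phi&-\phi&2\end{pmatrix}.$$
Its determinant $8-4\phi^2$ is negative, so $h$ has signature $(2,1)$. Fix $\sigma\in\operatorname{Aut}(\C)$ with $\sigma(\sqrt5)=-\sqrt5$, so that $\sigma(\phi)=-\phi^{-1}$. The conjugate form has determinant $8-4\phi^{-2}>0$ and is positive definite. Therefore the image $\Lambda'$ of $U(h,\mathcal O_E)$ in $PU(2,1)$ is a uniform arithmetic lattice.

The maps $\xi\mapsto\xi-h(\xi,e_i)e_i$, for $i=1,2,3$, define reflections $a',b',c'\in\Lambda'$. Put $d'=a'c'a'$; its polar vector is proportional to $e_3+\phi e_1$. These four reflections are distinct, and
\begin{equation}\label{values}
t(a',b')=0,\qquad t(a',c')=t(b',c')=t(a',d')=t(b',d')=\phi^2 .
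\end{equation}
Both $\phi^2$ and $\sigma(\phi^2)=\phi^{-2}$ lie in $[0,4)$. But $2\phi^{-2}<4$, so Lemma \ref{angles}(iii) gives the following.
\begin{itemize}
\item[$(*)$] If $v,w$ are distinct commuting reflections in $PU(2,1)$, then there is no reflection $u$ with $t(v,u)=t(w,u)=\phi^{-2}$.
\end{itemize}

By Selberg's lemma, $\Lambda'$ has a cofinal chain $(N_j')$ of torsion free subgroups. Let $\Lambda$, $N_j$, $f_j$, $a$, $b$ be given by Proposition \ref{galois}, and let $\Omega\subset\Lambda$ be given by Lemma \ref{finite}(iii). Both lattices are residually finite. So we can fix $k$ such that $N_k\cap\Omega=\emptyset$ and $a',b',c',d'$ have distinct images in $\Lambda'/N_k'$. Put $\Gamma'=N_k'$ and $\Gamma=N_k$. Let $A_1',\dots,A_4'$ be the $\Gamma'$-classes of $a',b',c',d'$, and put $A_i=f_k(A_i')$. Then $a\in A_1$ and $b\in A_2$. Since $\Gamma$ is normal in $\Lambda$, each $A_i$ lies in a single coset of $\Gamma$.

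Suppose that $\Delta'$ is a mirror graph on some of the classes $A_i'$, with all $\tau_{ij}\in\{0,\phi^2\}$. Let $\Delta$ be the mirror graph on the corresponding classes $A_i$, with the numbers $\sigma(\tau_{ij})$. By Proposition \ref{galois}(i), the maps $f_j$ for $j\geq k$ are isomorphisms $N_j'\backslash\Delta'\to N_j\backslash\Delta$. So Proposition \ref{completion} gives an isomorphism
\begin{equation}\label{theta}
\Theta:\widehat{G(\Delta')}\longrightarrow\widehat{G(\Delta)},\qquad
\eps\Theta=\eps,\quad\Theta(s_{a'})=s_a,\quad\Theta(s_{b'})=s_b,
\end{equation}
where the last two equalities hold whenever $A_1'$ and $A_2'$ are among the chosen classes. The three theorems of the introduction follow from two choices of $\Delta'$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Delta'$ be the mirror graph on $A_1',\dots,A_4'$ with $\tau_{ij}=\phi^2$ for $i\in\{1,2\}$ and $j\in\{3,4\}$, and with no other $\tau_{ij}$ chosen. Let $\Delta$ be the corresponding graph, whose edges have $t=\phi^{-2}$. Both graphs are bipartite, so they have no triangles.

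Suppose that $v_1,w_1,v_2,w_2$ is a $4$-cycle in $\Delta$, with $v_1,v_2\in A_1\cup A_2$. Modulo $\Gamma$, each $v_i$ is equal to $a$ or to $b$. Since $a$ and $b$ are commuting involutions, $(v_1v_2)^2\in\Gamma$. The normal subgroup $\Gamma$ misses $\Omega$, so $(v_1v_2)^2=1$ by Lemma \ref{finite}(iii). Thus $v_1$ and $v_2$ are distinct commuting reflections with the common neighbour $w_1$, which contradicts $(*)$. So $\Delta$ has no $4$-cycles.

By Proposition \ref{mirror}, $G=G(\Delta)$ is hyperbolic and embeds in some $SL_n(\Z)$. Let $H=\ker\eps$, a torsion free subgroup of finite index in $G$. Let $K=\ker\eps_3$ and $x=s_as_b$.

The vertices $a$ and $b$ are not adjacent, and by $(*)$ they have no common neighbour. By Lemma \ref{axis},
$$C_G(x^m)\subseteq\langle s_a,s_b\rangle\Gamma\subseteq K\qquad\text{for all }m\geq1.$$
In $\Delta'$, on the other hand, $c'$ is adjacent to both $a'$ and $b'$ by (\ref{values}). So by (\ref{theta}) the element $z=\Theta(s_{c'})$ of $\widehat G$ commutes with $s_a$ and $s_b$, and hence with $x$. Also $\eps_3(z)=1$, so $z\notin\overline K$. By Proposition \ref{criterion}, no finite index subgroup of $K$ is conjugacy separable. Since $H$ has finite index in $K$, the theorem follows.
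\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
Keep the same graphs, and let $H'$ be the kernel of $\eps$ on $G(\Delta')$. By (\ref{theta}), $\Theta$ restricts to an isomorphism $\widehat{H'}\to\widehat H$. By Proposition \ref{mirror}, $H'$ embeds in some $SL_n(\Z)$ and has a finite classifying space.

By (\ref{values}), $a',c',b',d'$ is an induced $4$-cycle of $\Delta'$. So the corresponding generators generate a subgroup $D\cong D_\infty\times D_\infty$, where $D_\infty$ is the infinite dihedral group. The elements $(s_{a'}s_{b'})^2$ and $(s_{c'}s_{d'})^2$ generate a copy of $\Z\times\Z$ of finite index in $D$, and it lies in $H'$.

The graph $\Gamma'\backslash\Delta'$ is itself a $4$-cycle, and the epimorphism $G(\Delta')\to W(\Gamma'\backslash\Delta')$ restricts to an isomorphism on $D$. So $D$ is a retract of $G(\Delta')$, and $\overline D=\widehat D$. Hence the closure of our copy of $\Z\times\Z$ in $\widehat{H'}\cong\widehat H$ is $\widehat\Z\times\widehat\Z$.
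\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
This time let $\Delta'$ be the mirror graph on $A_1',A_2',A_3'$ with $\tau_{12}=0$ and $\tau_{13}=\tau_{23}=\phi^2$, and let $\Delta$ correspond to it. A triangle in $\Delta$ would have one vertex in each class, which is impossible by Lemma \ref{angles}(ii) and $(*)$. In a $4$-cycle of $\Delta$, two opposite vertices $v_1\neq v_2$ would lie in the same class. Then $1\neq v_1v_2\in\Gamma$, which contradicts Lemma \ref{finite}(iii) and the choice of $\Gamma$. By Proposition \ref{mirror}, $G(\Delta)$ is hyperbolic and embeds in some $SL_n(\Z)$.

Let $L$ be the preimage under $\eps$ of the subgroup $\{(0,0,0),(1,1,1)\}$. A non-trivial element of finite order in $G(\Delta)$ lies in $W(\Delta)$, and is conjugate to some $s_v$ or to some $s_vs_w$ with $v,w$ adjacent. Its image under $\eps$ has one or two non-zero coordinates. So $L$ is a torsion free hyperbolic group.

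In $\Delta'$ the vertices $a',b',c'$ form a triangle, so $s_{a'}s_{b'}s_{c'}$ is an involution, and its image under $\eps$ is $(1,1,1)$. By (\ref{theta}), its image under $\Theta$ is an element of order $2$ in $\overline L=\widehat L$.
\end{proof}

\begin{rem}
In the proof of Theorem \ref{main}, let $y$ and $y'=gyg^{-1}$ be the elements of $H$ produced by Proposition \ref{criterion}. Since $g\notin K$, Lemma \ref{axis} shows that they have no non-trivial powers conjugate in $H$. By Dehn filling \cite{Os}, for a suitable $m$ the quotient of $H$ by the normal closure of $y^m$ is hyperbolic, and $y'$ has infinite order in it. But $(y')^m$ is trivial in every finite quotient of this group. So the construction also recovers the existence of a hyperbolic group that is not residually finite, which was first proved in \cite{O} by a different method.
\end{rem}

\end{document}
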